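\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathsf e}

\title[Failure of finite determinacy]{Length-minimality and local controllability are not finitely determined}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a strictly singular curve that has no length-minimizing subarc, but becomes length-minimizing after a change of the metric of arbitrarily high order along the curve. The same method gives a polynomial scalar-input system that is small-time locally controllable and loses this property under perturbations of arbitrarily high order. This answers in the negative a question posed by Agrachev in 1999. We also prove that local length-minimality and small-time local controllability are undecidable.
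\end{abstract}

\maketitle

\section{Introduction}

A basic problem in sub-Riemannian geometry, and in geometric control theory in general, is to recognize whether a given singular trajectory is optimal. The established method is to expand the end-point map up to some finite order and to apply an open mapping theorem. In this paper we prove that no method of this kind can be complete, even when the data are polynomials with rational coefficients.

Let $(M,\Delta,g)$ be a sub-Riemannian manifold with an orthonormal frame $(f_i)$ satisfying H\"ormander's condition. Once the initial point is fixed, a control $u\in L^2$ on $[0,T]$ determines a horizontal curve through $\dot\gamma=\sum u_if_i(\gamma)$. We write $F(u)=\gamma(T)$ for the end-point map and $F_J(u)=(F(u),\frac12\|u\|_2^2)$ for the extended one. The curve is \emph{singular} if $d_uF$ is not onto. It is \emph{strictly singular} if, moreover, every covector annihilating the image of $d_uF_J$ has zero last component. If $\gamma$ has constant speed and $F_J$ is open at $u$, then $\gamma$ is not length-minimizing.

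Strictly singular minimizers were discovered by Montgomery \cite{M94}, and large families were found by Liu and Sussmann \cite{LS95}. The second order analysis of $F_J$ is due to Goh \cite{G66} and to Agrachev and Sarychev \cite{AS96}. The third order is studied in \cite{BMP20}. Boarotto, Monti and Socionovo \cite{BMS} proved an open mapping theorem of any order and derived from it higher order Goh conditions in corank $1$. One motivation was the regularity of minimizers, which is now much better understood thanks to the examples in \cite{CJ25,CLN26} and the estimates in \cite{LL26}. The search for a general higher order theory of optimality continues, see \cite{B26}. Our first result sets a limit to any such theory.

\begin{theorem}\label{T1}
There exist a real-analytic sub-Riemannian manifold $(M,\Delta,g)$, a strictly singular curve $\gamma:[0,T_0]\to M$, and real-analytic metrics $g_N$ on $\Delta$, $N\in\N$, such that:
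\begin{itemize}
\item[i)] no subarc of $\gamma$ is length-minimizing for $g$;
\item[ii)] $g_N$ agrees with $g$ up to order $N$ along $\gamma$, and $\gamma$ is length-minimizing for $g_N$.
\end{itemize}
\end{theorem}

The extended end-point maps of $g$ and $g_N$ have the same differentials up to order $N$ at the control of $\gamma$. So $\gamma$ satisfies every necessary condition for minimality that depends on finitely many of these differentials, and yet none of its subarcs is minimizing.

The corresponding question for systems with drift is a classical open problem. The system
\begin{equation}\label{sys}
\dot q=f_0(q)+uf_1(q),\qquad q\in\R^n,\quad |u|\le1,\quad f_0(0)=0,
\end{equation}
is \emph{small-time locally controllable} (STLC) if, for every $T>0$, the points reached from $0$ at time $T$ with measurable controls form a neighborhood of $0$. The definition for several inputs is the same. Many sufficient conditions and many obstructions are known in terms of Lie brackets, see \cite{S87,K88,BM}. Agrachev \cite{A99} asked whether every analytic STLC system has an order $N$ such that all systems with the same Taylor polynomials of order $N$ are STLC. A companion conjecture states that the set reached at time $T$ contains a ball of radius $cT^N$, for some $N$. Jafarpour \cite{J20} proved that this bound implies a positive answer to the first question. To our knowledge, both problems have remained open. Both answers are negative.

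\begin{theorem}\label{T2}
Let $\Omega:\N\to\N$ be any computable function. There exist $n\in\N$ and polynomial vector fields $f_0,f_1$ on $\R^n$, with rational coefficients, such that:
\begin{itemize}
\item[i)] the system \eqref{sys} is STLC;
\item[ii)] for every $N$, it ceases to be STLC when a suitable monomial of degree larger than $N$ is added to $f_0$;
\item[iii)] for all large $j$, the set reached at time $1/j$ does not contain the ball of radius $1/\Omega(j)$ centered at $0$.
\end{itemize}
\end{theorem}

One may still hope for a criterion that uses all the coefficients of a polynomial system. Sontag \cite{So88} and Kawski \cite{K90} proved that deciding controllability is NP-hard. In fact it cannot be decided at all. Recall that $\mathcal A\subset\N$ is of class $\Pi^0_2$ if $\mathcal A=\{e\mid \forall i\ \exists j\ \mathcal R(e,i,j)\}$ for a decidable relation $\mathcal R$.

\begin{theorem}\label{T3}
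Let $\mathcal A\subset\N$ be of class $\Pi^0_2$. There exist a system \eqref{sys} and a sub-Riemannian frame, both given by polynomial vector fields with coefficients in $\mathbb Q[e]$, such that for each $e\in\N$ the following are equivalent:
\begin{itemize}
\item[i)] $e\in\mathcal A$;
\item[ii)] the system is STLC;
\item[iii)] the integral curve through $0$ of the first field of the frame has no length-minimizing subarc.
\end{itemize}
\end{theorem}

Take $\mathcal A$ such that neither $\mathcal A$ nor its complement is recursively enumerable. Then no computable list of effectively checkable sufficient conditions covers all STLC systems, and no such list of obstructions covers all the other systems. Also, in some fixed dimension and degree, the STLC systems do not form a semialgebraic set, since otherwise $\mathcal A$ would be finite or cofinite. The same conclusions hold for local length-minimality.

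The three theorems come from one construction. In Section \ref{S2} we associate with a Diophantine equation a system of Pfaffian constraints that can be fulfilled, in a nontrivial way, only by counting up to an integer solution. In Section \ref{S3} we let a control system pay the square of the violation of the constraints and collect a reward at the end of the count. The reward is small when the solution is large, and this gives Theorem \ref{T2}. The counting device is reminiscent of the two-phase simulation of discrete dynamics in \cite{Br95}.

In the sub-Riemannian case there are two further difficulties. A competitor may move backward, so that the integral of a square has no sign, and the count itself costs length. Section \ref{S4} deals with the first point. Its starting estimate is due to Liu and Sussmann \cite{LS95}. Iterated primitives of a constraint, together with the integrals of their squares, are used by Cavallucci, Le Donne and Nicolussi Golo \cite{CLN26}; we iterate both operations. In Section \ref{S5} we build motions whose cost in length is exactly refunded, using the identity behind Pythagorean hodographs \cite{FS90}. Theorems \ref{T1} and \ref{T3} are proved in Section \ref{S6}. Section \ref{S7} contains an explicit counterexample to Agrachev's question in $\R^9$, with four inputs, that needs no number theory.

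We end with some comments on the scope of the results. Outside Section \ref{S7}, dimensions and degrees are large and we do not compute them. The curve in Theorem \ref{T1} is not required to have corank $1$, and we do not know whether this can be achieved. The one deep result that we use is the theorem of Davis, Putnam, Robinson and Matiyasevich (DPRM) \cite{D73}: every recursively enumerable subset of $\Z^k$ is the projection of the set of integer zeros of a polynomial with integer coefficients.

\section{Integers and Pfaffian equations}\label{S2}

In this section we translate a Diophantine equation into constraints on paths. Fix $Q\in\Z[p_0,\dots,p_l]$ of degree at most $D\geq1$. A \emph{solution} is a point $p\in\Z^{l+1}$ with $Q(p)=0$ and $p_0\ne0$, and we let $|p|=\max|p_j|$. We call $Q$ \emph{unbounded} if it has solutions with arbitrarily large $|p_0|$. Constants denoted by $C$ may depend on $Q$.

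Let $m=3l+6$ and $K=D+4$. On $\R^m$ we use the coordinates
\[
y=(a,\chi,r,b,c,\sigma),\qquad a,\chi,r\in\R,\quad b,c,\sigma\in\R^{l+1}.
\]
Let $P(y,\dot y)$ be the polynomial map whose components, for $j=0,\dots,l$, are
\begin{gather}
\sigma_j\dot b_j,\quad (a-\sigma_j)\dot c_j,\quad (b_j-c_j)(b_j-c_j-a)\dot\sigma_j,\quad b_j\dot a,\quad c_j\dot a,\label{C1}\\
\chi\sigma_j,\quad \chi\,a^DQ(c/a),\quad \chi\,(rc_0-a),\label{C2}
\end{gather}
and let $G(y)=(a\chi)^{4K}$. The constraints \eqref{C1} make $b_j$ and $c_j$ advance in turn by steps of size $a$. The constraints \eqref{C2} check the result whenever $\chi\neq0$.

\begin{lemma}\label{stair}
Let $p$ be a solution and let $\alpha>0$. There is a closed polygonal path starting at $0\in\R^m$, with sides parallel to the axes, along which $P=0$, $0\le G\le\alpha^{8K}$ and $G\not\equiv0$. Two sides have length $1/|p_0|$. The other sides have length $\alpha$, and their number does not depend on $\alpha$.
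\end{lemma}

\begin{proof}
Move $r$ to $1/p_0$ and then $a$ to $\alpha$. From a position with $b_j=c_j$ and $\sigma_j=0$, consider the following four moves: add $\alpha$ to $b_j$; move $\sigma_j$ to $\alpha$; add $\alpha$ to $c_j$; move $\sigma_j$ to $0$. They satisfy \eqref{C1}, and so do their reverses. Repeating them, we reach $b=c=\alpha p$ and $\sigma=0$. So far $\chi=0$. Now the factors of $\chi$ in \eqref{C2} vanish, and we move $\chi$ to $\alpha$. Finally, we retrace the whole path.
\end{proof}

The converse holds in a stable form. We say that a path $y$ \emph{detects} the solution $p$ if $2|p_0|\max|r|\ge1$.

\begin{lemma}\label{detect}
There is $T_0\in(0,1]$ with the following property. Let $y:[0,T]\to\R^m$ be $1$-Lipschitz, with $T\le T_0$, $y(0)=0$ and $\eta=\max|a\chi|>0$. If $|P(y,\dot y)|\le\eta^K$ a.e., then $y$ detects a solution $p$ with $|p|\le2/\eta$.
\end{lemma}

\begin{proof}
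We have $|y|\le1$ and $\eta\le T_0^2$. Choose $t_0$ where $|a\chi|=\eta$, so that $|a(t_0)|,|\chi(t_0)|\ge\eta$. Let $t_1<t_0$ be the last time at which $|a|=\eta/2$. On $[t_1,t_0]$ we have $|a|\ge\eta/2$, and $|\dot a|\ge\eta/2$ on a set of positive measure. By the last two constraints in \eqref{C1}, there is $t_2\in[t_1,t_0]$ at which $|b|+|c|\le C\eta^{K-1}$.

Fix $j$ and omit it from the notation. Let $\ee(\theta)=\exp(2\pi i\theta)-1$, and on $[t_1,t_0]$ consider
\[
Y=\sigma\,\ee(b/a)+(a-\sigma)\,\ee(c/a).
\]
Then $|Y(t_2)|\le C\eta^{K-2}$ and
\[
\dot Y=\dot\sigma\big(\ee(b/a)-\ee(c/a)\big)+\dot a\,\ee(c/a)
+\ee'(b/a)\,\sigma\frac{a\dot b-b\dot a}{a^2}+\ee'(c/a)\,(a-\sigma)\frac{a\dot c-c\dot a}{a^2}.
\]
We have $|\ee(b/a)-\ee(c/a)|=|\ee((b-c)/a)|$, and $|\ee(\theta)|$ is bounded both by $2\pi|\theta|$ and by $4\pi|\theta||\theta-1|$. So each term is bounded by $Ca^{-2}$ times the size of the expressions \eqref{C1}. Hence $|\dot Y|\le C\eta^{K-2}$ and $|Y(t_0)|\le C\eta^{K-2}$.

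At time $t_0$, \eqref{C2} gives $|\sigma_j|\le\eta^{K-1}$, and therefore $|\ee(c_j/a)|\le C\eta^{K-3}$ for all $j$. So the vector $c/a$, whose entries are at most $1/\eta$, is within $C\eta^{K-3}$ of some $p\in\Z^{l+1}$ with $|p|\le2/\eta$. Using \eqref{C2} again, we get
\[
|Q(p)|\le\eta^{K-1-D}+C\eta^{1-D}\eta^{K-3}\le C\eta^2,\qquad |r(t_0)p_0-1|\le C\eta^{K-3}.
\]
For small $T_0$, the integer $Q(p)$ is zero and $|r(t_0)p_0|\ge1/2$.
\end{proof}

Pointwise bounds on $P$ will come from the following version of the estimate of Liu and Sussmann. Given a $1$-Lipschitz function $x:[0,L]\to\R$, we let
\begin{equation}\label{B}
B=\{s\mid\dot x(s)<1/2\},\qquad \ell=|B|.
\end{equation}

\begin{lemma}\label{peak}
Let $H:[0,L]\to\R$ be $\Lambda$-Lipschitz, with $H(0)=0$ and $\int H^2dx\le\varepsilon$ for some $\varepsilon\geq0$. Then
\[
\max|H|\le18\Lambda\ell+(12\Lambda\varepsilon)^{1/3},\qquad \int_0^LH^2ds\le2\varepsilon+3\ell\max H^2.
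\]
\end{lemma}

\begin{proof}
The second inequality follows from $\dot x\ge\frac12-\frac32\mathbf 1_B$. If $\beta=\max|H|$, then $\int H^2ds\ge\beta^3/(3\Lambda)$. Hence $\beta^3\le6\Lambda\varepsilon+9\Lambda\ell\beta^2$, which gives the first one.
\end{proof}

\section{Open mapping property for scalar-input systems}\label{S3}

In this section we prove Theorem \ref{T2}. First we show that a single input can move the coordinates of $y$ one at a time. For $h\in\R^4$ and $k\in\N$, let
\[
E_k(h)=k^2h_1^2h_4+3k(1-k)h_1h_2h_3+(1-k)(1-2k)h_2^3,
\]
and define $\phi:\R^4\to\R^m$ by $\phi_i=h_1\prod_{j\ne i}E_{j+3}^2$, with $i,j\in\{1,\dots,m\}$. The map $\phi$ is homogeneous of odd degree. We consider the following system of type \eqref{sys} on $\R^{m+5}$:
\begin{equation}\label{SQ}
\begin{gathered}
\dot h_1=h_2,\quad\dot h_2=h_3,\quad\dot h_3=h_4,\quad\dot h_4=u,\\
\dot y=\phi(h),\qquad \dot z=|P(y,\phi(h))|^2-G(y).
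\end{gathered}
\end{equation}

\begin{lemma}\label{pulse}
Fix $\tau>0$ and $i\in\{1,\dots,m\}$. For every small $s\in\R$ there is a control on $[0,\tau]$ that steers $h$ from $0$ to $0$, keeps $y_j$ constant for $j\ne i$, and changes $y_i$ monotonically by $s$. Its sup norm tends to $0$ with $s$.
\end{lemma}

\begin{proof}
Where $h_1>0$, we have $E_k(h)=k^3h_1^{3-1/k}(h_1^{1/k})'''$. Take $h_1(t)=\lambda\,(t(\tau-t))^{i+3}$. Then $h(0)=h(\tau)=0$, and for $\lambda\neq0$ the polynomial $t\mapsto E_k(h(t))$ vanishes identically if and only if $k=i+3$. Thus $\phi_j(h)\equiv0$ for $j\ne i$, while $\phi_i(h)$ has the sign of $\lambda$ outside a finite set. The increment of $y_i$ is a positive constant times an odd power of $\lambda$.
\end{proof}

\begin{proposition}\label{dich1}
There is $T_0>0$ such that, for every trajectory of \eqref{SQ} starting at $0$ and every $T\le T_0$, either $z(T)\ge0$, or $y|_{[0,T]}$ detects a solution $p$ with $z(T)\ge-1/|p|$.
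\end{proposition}

\begin{proof}
For small $T_0$, the path $y$ is $1$-Lipschitz and $|P(y,\phi(h))|$ is $C$-Lipschitz. Assume that $z(T)<0$. Then $\eta=\max|a\chi|>0$ and $\int|P|^2dt\le\eta^{4K}$. Lemma \ref{peak} with $x(t)=t$ gives $|P|\le C\eta^{4K/3}\le\eta^K$. By Lemma \ref{detect}, $y$ detects a solution with $|p|\le2/\eta$. Finally, $z(T)\ge-\eta^{4K}\ge-\eta/2\ge-1/|p|$.
\end{proof}

\begin{proposition}\label{stlc}
The system \eqref{SQ} is STLC if and only if $Q$ is unbounded.
\end{proposition}

\begin{proof}
A solution detected in time $T$ satisfies $2|p_0|T\ge1$. So, if $Q$ is not unbounded, Proposition \ref{dich1} gives $z(T)\ge0$ for all small $T$.

Now let $Q$ be unbounded and fix $T>0$. Choose a solution with $|p_0|$ large, and then choose $\alpha$ small. By Lemma \ref{pulse}, the polygonal path of Lemma \ref{stair} can be followed in time $T/3$. This reaches a point with $h=0$, $y=0$ and $z=-\int G<0$. We also reach such a point with $z>0$, by following a small rectangle in the $(b_0,a)$-plane: there $G=0$ and $b_0\dot a\not\equiv0$. Multiplying either control by $\lambda\in[0,1]$ preserves the final conditions $h=0$ and $y=0$, because $\phi$ is homogeneous. Hence there is $\varepsilon>0$ such that all points $(0,0,z)$ with $|z|\le\varepsilon$ are reached at time $T/3$.

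Let $(h^*,y^*,z^*)$ be close to $0$. On $[2T/3,T]$ we steer the controllable linear system for $h$ from $0$ to $h^*$, with a control of size $O(|h^*|)$. This shifts $y$ by a small vector $\bar y$. On $[T/3,2T/3]$ we steer $y$ from $0$ to $y^*-\bar y$ by Lemma \ref{pulse}. These two stages shift $z$ by a number $\bar z$ that tends to $0$ with $(h^*,y^*)$. On $[0,T/3]$ we reach $(0,0,z^*-\bar z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\Omega^*(k)=2^k+2\max_{j\le2k}\Omega(j)$. By the DPRM theorem, there is $Q$ whose integer zeros project, on the coordinates $(p_0,p_1)$, onto the set $\{(k,\Omega^*(k))\mid k\ge1\}$. It is unbounded, so Proposition \ref{stlc} gives i).

A solution detected in time $1/j$ has $p_0\ge j/2$, and so $|p|\ge2\Omega(j)$. Thus iii) follows from Proposition \ref{dich1}.

Finally, suppose that a $1$-Lipschitz path with $y(0)=0$ detects a solution $p$, and let $\bar r=\max|r|$. Then
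\begin{equation}\label{flat}
\frac1{|p|}\le2^{-p_0}\le2^{-1/(2\bar r)},\qquad \int_0^T r^{2N}dt\ge\frac{\bar r^{\,2N+1}}{2N+1}.
\end{equation}
We add $r^{2N}$ to the equation for $z$, which does not affect $h$ and $y$. Since $\bar r\le T$, Proposition \ref{dich1} and \eqref{flat} show that the new system has $z(T)\ge0$ for all small $T$. This proves ii).
\end{proof}

\begin{remark}
An analytic STLC system satisfies the Lie algebra rank condition, and is then STLC also with piecewise constant controls $u=\pm1$, see \cite{S87}. So Theorem \ref{T2} also holds for the pair of vector fields $f_0\pm f_1$, with finitely many switchings.
\end{remark}

\section{Iterated integrals and backward motion}\label{S4}

In this section we prove two estimates for real functions. We keep the notation \eqref{B}. Given a Lipschitz function $\Phi:[0,L]\to\R$, we define its \emph{words} by induction. The function $\Phi$ is a word of degree $1$. If $W$ is a word of degree $n$, then
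\[
IW(s)=\int_0^sW\,dx\qquad\text{and}\qquad I(W^2)(s)=\int_0^sW^2\,dx
\]
are words of degree $n+1$ and $2n+1$, respectively. There are finitely many words of each degree.

\begin{proposition}\label{words}
For every $\delta>0$ there exist $N_0\in\N$ and $C>0$ with the following property. If $\Phi$ is $\Lambda$-Lipschitz, $\Phi(0)=0$, and all words of degree at most $N_0$ vanish at $L$, then
\[
\int_0^L|\Phi|^\delta ds\le C\Lambda^\delta\ell^{1+\delta}.
\]
\end{proposition}

\begin{proof}
Each word is homogeneous in $\Phi$, so we can assume $\Lambda=1$. We extend the functions to $\R$ with $\dot x=1$ and $\Phi=0$ outside $[0,L]$. The words of degree at most $N_0$ then vanish outside $[0,L]$.

\emph{Step 1.} If $W$ has degree $n$ and $2n+1\le N_0$, then $|W|\le C\ell^n$. Indeed, by induction on $n$ we have $|\dot W|\le C\ell^{n-1}$, while $\int W^2dx=0$, and Lemma \ref{peak} applies. In particular, we can assume $\ell>0$.

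\emph{Step 2.} Fix $s_0\in\R$ and $\theta\in(0,1/10]$ such that
\begin{equation}\label{dens}
|B\cap[s_0-\varrho,s_0+\varrho]|\le\theta^2\varrho\qquad\text{for all }\varrho>0.
\end{equation}
Let $(H_{n,\varrho})$ be the statement that $|W|\le C(\theta\varrho)^{\deg W}$ on $[s_0-\varrho,s_0+\varrho]$ for all words of degree at most $n$. We claim that $(H_{8n+1,\varrho})$ implies $(H_{n,\theta\varrho})$, with a new constant that depends only on $n$ and on the old one.

By translation and scaling, we can assume $s_0=0$, $x(0)=0$ and $\varrho=1$. By \eqref{dens}, we have $|x(\pm1)|>1/4$. Fix $\varphi_0,\dots,\varphi_n\in C_c^\infty(-\frac14,\frac14)$, equal to $1$ on $[-\frac18,\frac18]$, such that $\varphi_j=1$ on the support of $\varphi_{j+1}$. If $\deg W\le n$, then $6n+1$ integrations by parts give
\begin{equation}\label{loc}
\Big|\int_{-1}^1\varphi_j(x)^2W^2dx\Big|=\Big|\int_{-1}^1(\varphi_j^2)^{(6n+1)}(x)\,I^{6n+1}(W^2)\,dx\Big|\le C\theta^{6n}.
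\end{equation}
Here we used that the word $I^{6n+1}(W^2)$ has degree between $6n$ and $8n+1$.

Let $J_j=\{s\in[-1,1]\mid x(s)\in\operatorname{supp}\varphi_j\}$. We show by induction on $j$ that
\[
|W|\le C\theta^{2\min\{j,\deg W\}}\quad\text{on }J_j,\qquad\text{whenever }\deg W\le n.
\]
This is clear for $j=0$. Assume it for some $j<n$. By the definition of words, $|\dot W|\le C\theta^{2\min\{j,\deg W-1\}}$ on $J_j$. The same bound then holds for the derivative of $\varphi_j(x)W$ on $[-1,1]$. Lemma \ref{peak} on $[-1,1]$, together with \eqref{dens} and \eqref{loc}, yields
\[
|\varphi_j(x)W|\le C\theta^{2\min\{j,\deg W-1\}+2}+C\theta^{2n}\le C\theta^{2\min\{j+1,\deg W\}}.
\]
Since $\varphi_j(x)=1$ on $J_{j+1}$, the induction is complete. The claim follows because $[-\theta,\theta]\subset J_n$.

\emph{Step 3.} Fix an integer $k\ge4/\delta$. Let $n_0=1$, $n_{i+1}=8n_i+1$ and $N_0=2n_k+1$. By Step 1, $(H_{n_k,\ell/\theta})$ holds. Applying Step 2 $k$ times, we get $|\Phi(s_0)|\le C\ell\theta^k$. Consider the maximal function
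\[
\mathcal M(s)=\sup_{\varrho>0}\varrho^{-1}|B\cap[s-\varrho,s+\varrho]|\in(0,2].
\]
We take $\theta^2=\mathcal M(s_0)$ when $\mathcal M(s_0)\le1/100$, and we use Step 1 otherwise. This gives $|\Phi|\le C\ell\mathcal M^{k/2}$ everywhere, and so $|\Phi|^\delta\le C\ell^\delta\mathcal M^2$. By the Hardy--Littlewood maximal theorem, $\int\mathcal M^2\le C\ell$.
\end{proof}

\begin{lemma}\label{chain}
Let $\kappa>0$, and let $\Gamma:[0,L]\to[0,\infty)$ be continuous with $\Gamma(0)=\Gamma(L)=0$. Let $\Theta:[0,L]\to\R$ be any function such that
\[
\Theta(s')-\Theta(s)\le(s'-s)^{1+\kappa}+\Gamma(s)+\Gamma(s')\qquad\text{for }s<s'.
\]
Then $\Theta(L)-\Theta(0)\le C_\kappa\int_0^L\Gamma^{\kappa/(1+\kappa)}ds$.
\end{lemma}

\begin{proof}
Let $\Gamma_\varepsilon=\Gamma^{\kappa/(1+\kappa)}+\varepsilon$ with $\varepsilon>0$. Starting from $s_0=0$, let $s_{i+1}$ be the first $s\in(s_i,L]$ with $\int_{s_i}^s\Gamma_\varepsilon=(s-s_i)^{1+\kappa}$, and let $s_{i+1}=L$ if there is none. Each length $\tau_i=s_{i+1}-s_i$, except possibly the last one, is at least $\varepsilon^{1/\kappa}$. So the process ends, and $\sum\tau_i^{1+\kappa}\le\int_0^L\Gamma_\varepsilon$.

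Each interval $[s_i,s_{i+1}]$ contains a point $t_i$ with $\Gamma(t_i)\le\tau_i^{1+\kappa}$. For the last interval we take $t_i=L$, and for the others we use the mean value theorem. Adding the hypothesis over consecutive points of $0,t_0,t_1,\dots$, we get $\Theta(L)-\Theta(0)\le C_\kappa\sum\tau_i^{1+\kappa}$. Now let $\varepsilon\to0$.
\end{proof}

\section{Pulses of constant slope}\label{S5}

In this section we construct short motions whose excess of length equals the integral of a state variable $R$. We then show that no competitor can collect this integral without paying for it.

For $\rho,\tau\in\R$, let $A=(\rho^2-\tau^2)^4$. For a unit vector $\nu=(\nu_1,\nu_2,\nu_3,\nu')\in\R^3\times\R^m$, we set $\rho=\nu_1$ and
\[
w^\nu(\tau)=A\cdot(1,\tau,\nu)\in\R^{m+5}.
\]
The function $|\ddot w^\nu|^2=2(\partial_\tau^2A)^2+(\partial_\tau^2(\tau A))^2$ is a polynomial in $(\rho,\tau)$. It is even in each variable and divisible by $(\rho^2-\tau^2)^4$. By homogeneity,
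\[
\lambda(\rho)=\int_0^\rho\tfrac12|\ddot w^\nu|^2d\tau\Big/\int_0^\rho A\,d\tau
\]
is a combination of $\rho^4$ and $\rho^6$ with rational coefficients. The polynomial
\[
\Psi(\rho,\tau)=\int_0^\tau\big(\tfrac12|\ddot w^\nu|^2-\lambda(\rho)A\big)\,d\tau
\]
vanishes for $\tau=\pm\rho$, and $\partial_\tau\Psi$ is divisible by $(\rho^2-\tau^2)^4$. Hence $\Psi$ is divisible by $(\rho^2-\tau^2)^5$. We call a unit vector $\nu$ \emph{admissible} if $\nu_2=\lambda(\nu_1)$.

We write $w=(w_0,w_1,\hat w)\in\R\times\R\times\R^{m+3}$. We denote by $R$ the second coordinate of $\hat w$, and by $v\in\R^m$ its last $m$ coordinates. In the space of triples $\zeta=(w,\omega,\psi)\in\R^{m+5}\times\R^{m+5}\times\R$, let $Z=Z_0\cup Z_1$, where
\begin{align*}
Z_0&=\{w_0=0,\ \hat w=0\},\\
Z_1&=\big\{\big(w^\nu(\tau),\dot w^\nu(\tau),\Psi(\rho,\tau)\big)\mid\nu\text{ admissible},\ \tau^2\ne\rho^2\big\}.
\end{align*}

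The set $Z$ is algebraic. Indeed, on $Z_1$ we have $\tau=w_1/w_0$ and $\nu=\hat w/w_0$. So $Z_1$ is defined in $\{w_0\ne0\}$ by rational equations whose denominators are powers of $w_0$. We clear the denominators, multiply once more by $w_0$, and add the equation $|\hat w|^2-w_0^2=0$. The resulting polynomials define $Z$, and we let $\Phi$ be the sum of their squares.

We define $S:Z\to\R$ by $S=0$ on $Z_0$ and $S=\psi$ on $Z_1$. On $Z\cap\{|\zeta|\le1\}$ the parameter $\tau$ is bounded, and we have
\begin{equation}\label{small}
|R|\le|w_0|,\qquad|S|\le C|w_0|^{5/4},\qquad\text{and, on }Z_1,\quad|\ddot w^\nu(\tau)|\le C|w_0|^{1/2}.
\end{equation}

We consider the system, with controls $(u_0,u_1,u')\in\R\times\R\times\R^{m+5}$,
\begin{equation}\label{PS}
\dot w=u_0\,\omega,\qquad\dot\omega=u',\qquad\dot\psi=u_1-u_0R.
\end{equation}
For an admissible $\nu$ with $\rho>0$, the \emph{pulse} with parameter $\nu$ is the control
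\[
u_0=1,\qquad u_1=\tfrac12|\ddot w^\nu|^2,\qquad u'=\ddot w^\nu,\qquad\tau\in[-\rho,\rho].
\]
It steers $\zeta$ from $0$ to $0$ within $Z$. Its Euclidean norm is exactly $1+u_1$. Since $\psi$ returns to $0$, its length is $\int(1+R)u_0$. So pulses give equality in the next estimate.

\begin{proposition}\label{calib}
There exist $N_0\in\N$ and $L_0>0$ with the following property. Let $\zeta:[0,L]\to\R^{2m+11}$ solve \eqref{PS}, with $L\le L_0$, $|(u_0,u_1,u')|\le1$ and $\zeta(0)=\zeta(L)=0$. Let $x(s)=\int_0^su_0$, and assume that the words of $\Phi\circ\zeta$ of degree at most $N_0$ vanish at $L$. Then
\[
\int_0^L(1+R)u_0\,ds\le L-\frac\ell8.
\]
\end{proposition}

\begin{proof}
Let $\bar\zeta(s)$ be a point of $Z$ closest to $\zeta(s)$, and let $d(s)=|\zeta(s)-\bar\zeta(s)|$. Both points are $O(L_0)$. Define
\[
\Theta(s)=\int_0^s(1+R)u_0+S(\bar\zeta(s))-s+\tfrac14|B\cap[0,s]|.
\]
Fix $s<s'$ and let $\beta=s'-s+(d(s)+d(s'))^{1/2}$, which is small with $L_0$. We claim that
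\begin{equation}\label{pair}
\Theta(s')-\Theta(s)\le C\beta^{11/10}.
\end{equation}
In the two cases below, all integrals are over $[s,s']$, and $\Delta x=\int u_0$.

\emph{Case 1: $|w_0(s)|\le\beta^{9/10}$.} By \eqref{small}, $|S|\le C\beta^{9/8}$ at $\bar\zeta(s)$ and $\bar\zeta(s')$, and $|R|\le C\beta^{9/10}$ on $[s,s']$. Since $\Delta x\le s'-s-\frac12|B\cap[s,s']|$, we get \eqref{pair}.

\emph{Case 2: $|w_0(s)|>\beta^{9/10}$.} Then $\bar\zeta(s)$ and $\bar\zeta(s')$ lie in $Z_1$, and their first coordinates are at least $\beta^{9/10}/2$. Let $(\nu,\tau)$ and $(\tilde\nu,\tilde\tau)$ be their parameters. By \eqref{PS}, $w(s')=w(s)+\omega(s)\Delta x+O(\beta^2)$, and therefore
\[
w^{\tilde\nu}(\tilde\tau)=w^\nu(\tau+\Delta x)+O(\beta^2).
\]
Dividing each of the two vectors by its first coordinate, we obtain
\[
|\tilde\nu-\nu|+|\tilde\tau-\tau-\Delta x|\le C\beta^{11/10}.
\]
The functions $\dot w^\nu$ and $\Psi$ are polynomial in the parameters. Hence, up to errors $O(\beta^{11/10})$, the increment of $\omega$ on $[s,s']$ is $\ddot w^\nu(\tau)\Delta x$, the increments of $\psi$ and of $S(\bar\zeta)$ are $\partial_\tau\Psi\,\Delta x$, and $\int Ru_0$ is $\lambda(\rho)A\,\Delta x$.

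Let $V=(1,\frac12|\ddot w^\nu(\tau)|^2,\ddot w^\nu(\tau))$, so that $|V|=1+\frac12|\ddot w^\nu(\tau)|^2$. Up to the same errors, we have found
\[
\int(u_0,u_1,u')=V\Delta x,\qquad\int(1+R)u_0+S(\bar\zeta(s'))-S(\bar\zeta(s))=|V|\Delta x.
\]
By the first relation, $|V|\Delta x=\int\langle V/|V|,(u_0,u_1,u')\rangle+O(\beta^{11/10})$. The integrand is at most $1$. By \eqref{small}, $V$ is close to $(1,0,0)$ for small $L_0$, so the integrand is at most $3/4$ on $B$. This proves \eqref{pair}.

We apply Lemma \ref{chain} to a multiple of $\Theta$, with $\kappa=1/10$ and $\Gamma=d^{11/20}$, and we get
\[
\int_0^L(1+R)u_0\le L-\frac\ell4+C\int_0^Ld^{1/20}.
\]
By the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR}, there is $\delta>0$ such that $\operatorname{dist}(\cdot,Z)^{1/20}\le C|\Phi|^\delta$ on the unit ball. Let $N_0$ be given by Proposition \ref{words} for this $\delta$. The last term above is then at most $C\ell^{1+\delta}\le CL_0^\delta\ell$, which is at most $\ell/8$ for small $L_0$.
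\end{proof}

\section{Length-minimality of a strictly singular extremal}\label{S6}

In this section we prove Theorems \ref{T1} and \ref{T3}. We add to \eqref{PS} a control $u_2$ and the variables $y\in\R^m$ and $\mu,\xi,z\in\R$, with
\begin{equation}\label{SR}
\begin{gathered}
\dot y=u_0v,\qquad\dot\mu=u_2,\qquad\dot\xi=u_0(1+R+\mu),\\
\dot z=u_0\big(\mu^2+|P(y,v)|^2-G(y)\big).
\end{gathered}
\end{equation}
We also add one variable for each word of $\Phi(\zeta)$ with degree between $2$ and $N_0$. The variables $IW$ and $I(W^2)$ have derivatives $u_0W$ and $u_0W^2$.

The resulting system on $\R^n$ is linear in $u=(u_0,u_1,u_2,u')$. It defines polynomial vector fields $f_0,\dots,f_{m+7}$ with rational coefficients, which are linearly independent on the open set $\{1+R+\mu>0\}$. Let $M$ be their orbit through $0$ in this set. By the orbit theorem for analytic vector fields \cite[Chapter 5]{AS04}, $M$ is an analytic manifold on which the fields satisfy H\"ormander's condition. We let $\Delta$ be their span, and $g$ the metric making them orthonormal.

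Let $\gamma$ be the integral curve of $f_0$ through $0$. Along $\gamma$ we have $\xi=t$, and all other coordinates vanish. The fields do not depend on $\xi$, so every subarc of $\gamma$ is a translate of some $\gamma|_{[0,T]}$.

These arcs are strictly singular. Indeed, $[f_2,[f_2,f_0]]=2\partial_z$ is tangent to $M$, while the $z$-component of $d_uF$ vanishes. So $d_uF$ is not onto. A variation of $\mu$ that vanishes at both ends and has integral $1$ is mapped by $d_uF_J$ to $(\partial_\xi,0)$. The constant variation $1/T$ of $u_0$ is mapped to $(\partial_\xi,1)$. Hence $(0,1)$ is in the image of $d_uF_J$.

\begin{proposition}\label{nonmin}
If $Q$ is unbounded, then $\gamma|_{[0,T]}$ is not length-minimizing for any $T>0$.
\end{proposition}

\begin{proof}
For small $\rho>0$ and any coordinate vector $\mathbf e_i$ of $\R^m$, there is an admissible $\nu$ with $\nu_1=\rho$ and $\nu'=\pm\frac12\mathbf e_i$. The corresponding pulse lasts $2\rho$, and it moves $y$ monotonically by a fixed positive multiple of $\pm\rho^9\mathbf e_i$. Thus we can follow the polygonal path of Lemma \ref{stair} with one pulse for each side, keeping $\mu=0$. Choosing $|p_0|$ large and then $\alpha$ small, we can make the length of this stage less than $T/4$.

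During this stage $\Phi(\zeta)=0$ and $P=0$, and $\xi$ increases by exactly the length traveled. At the end, all coordinates other than $\xi$ and $z$ vanish. Moreover, $z=-\int G=-\varepsilon^2T/4$ for some $\varepsilon>0$ that tends to $0$ with $\alpha$.

Next, for a time $T/2$, we take $u_0=1$, $u_1=0$, $u'=0$ and $\mu(t)=\varepsilon\sin(2\pi t/T)$. This brings $z$ back to $0$ and increases $\xi$ by $T/2+\varepsilon T/\pi$. The length of this stage is at most $T/2+\pi^2\varepsilon^2/(2T)$. For small $\varepsilon$ we are now at a point of $\gamma$ before $\gamma(T)$, and we follow $\gamma$ up to $\gamma(T)$. The total length is at most
\[
T-\frac{\varepsilon T}\pi+\frac{\pi^2\varepsilon^2}{2T}<T.\qedhere
\]
\end{proof}

\begin{proposition}\label{dich2}
There is $T_0>0$ with the following property. Let $T\le T_0$, and let a horizontal curve of length $L<T$ join $\gamma(0)$ to $\gamma(T)$. Then its component $y$ detects a solution $p$ with $L\ge T-1/|p|$.
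\end{proposition}

\begin{proof}
We parameterize the curve by arc-length and let $x=\int u_0$. For small $T_0$, the curve stays close to $0$ and $y$ is $1$-Lipschitz. All coordinates other than $\xi$ vanish at time $L$. So Proposition \ref{calib} gives
\begin{equation}\label{TL}
T=\xi(L)\le L-\frac\ell8+\int_0^L|\mu|\,ds.
\end{equation}
Let $\eta=\max|a\chi|$ and $H=(\mu^2+|P(y,v)|^2)^{1/2}$. The function $H$ is $C$-Lipschitz, and $z(L)=0$ implies $\int H^2dx\le\eta^{4K}$. By Lemma \ref{peak},
\[
\max H\le C(\ell+\eta^{4K/3}),\qquad\int_0^LH^2ds\le C(\ell^3+\eta^{4K}).
\]
Hence $\int|\mu|\le C\ell^{3/2}+C\eta^{2K}$.

If $\eta^{4K/3}\le\ell$, then $\int|\mu|\le C\ell^{3/2}\le\ell/8$, because $\ell\le T_0$. By \eqref{TL}, this contradicts $L<T$. Therefore $\ell<\eta^{4K/3}$. Since $\dot y=u_0v$ with $|u_0|\le1$, the form of \eqref{C1} and \eqref{C2} gives
\[
|P(y,\dot y)|\le|P(y,v)|\le C\eta^{4K/3}\le\eta^K.
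\]
By Lemma \ref{detect}, $y$ detects a solution with $|p|\le2/\eta$. By \eqref{TL}, we conclude that $T-L\le C\eta^{2K}\le\eta/2\le1/|p|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $Q$ as in the proof of Theorem \ref{T2}, and $T_0$ as in Proposition \ref{dich2}. Claim i) is Proposition \ref{nonmin}. For $N\in\N$, choose an integer $C_N$ such that
\[
C_N\frac{t^{2N+1}}{2N+1}\ge2^{-1/(2t)}\qquad\text{for }0<t\le1,
\]
and let $g_N=(1+C_Nr^{2N})^2g$. Since $r=0$ along $\gamma$, the two metrics agree up to order $N$ along $\gamma$.

Consider a horizontal curve from $\gamma(0)$ to $\gamma(T_0)$, parameterized by $g$-arc-length on $[0,L]$. Its $g_N$-length is $L+C_N\int_0^Lr^{2N}ds$. If $L\ge T_0$, this is at least $T_0$. If $L<T_0$, then by Proposition \ref{dich2} and \eqref{flat} it is at least $L+1/|p|\ge T_0$. This proves ii).
\end{proof}

\begin{remark}
An orthonormal frame for $g_N$ is given by $f_i/(1+C_Nr^{2N})$. Along the trajectory of a control at $L^2$-distance $\varepsilon$ from the control of $\gamma$, we have $r=O(\varepsilon)$. By Gronwall's lemma, the two end-point maps then differ by $O(\varepsilon^{2N})$. So their differentials agree up to order $N$, as stated in the Introduction.
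\end{remark}

\begin{proof}[Proof of Theorem \ref{T3}]
Consider the set of pairs $(e,k)$, with $k\ge1$, such that for every $i\le k$ there is $j$ with $\mathcal R(e,i,j)$. This set is recursively enumerable. By the DPRM theorem, it is the projection on the coordinates $(e,p_0)$ of the integer zeros of a polynomial $Q(e,p_0,\dots,p_l)$. Then $Q(e,\cdot)$ is unbounded if and only if $e\in\mathcal A$.

We build \eqref{SQ} and \eqref{SR} from $Q(e,\cdot)$, with the same $D$ for all $e$. The data of Section \ref{S5} depend only on $m$, so the coefficients of both systems are in $\mathbb Q[e]$. By Proposition \ref{stlc}, i) and ii) are equivalent. By Proposition \ref{nonmin}, i) implies iii). If $e\notin\mathcal A$, then $|p_0|$ is bounded on the solutions, and no solution is detected by a short curve. By Proposition \ref{dich2}, short subarcs of $\gamma$ are then length-minimizing.
\end{proof}

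\section{An explicit example}\label{S7}

In this section we give a direct counterexample to Agrachev's question, in which the count is replaced by an exponential decay. Here $a,c,\chi,w$ are scalar variables. On $\R^9$, with coordinates $a,c,\chi,w$, their four velocities, and $z$, we consider the system
\begin{equation}\label{EX}
\begin{gathered}
\ddot a=u_1,\qquad\ddot c=u_2,\qquad\ddot\chi=u_3,\qquad\ddot w=u_4,\qquad|u_i|\le1,\\
\dot z=(c\dot a)^2+c^2(a\dot w+w)^2+\chi^2(a-c^2)^2-(c\chi w)^{12}.
\end{gathered}
\end{equation}

\begin{theorem}
The system \eqref{EX} is STLC. For every $N\in\N$, it ceases to be STLC when $c^{2N}$ is added to the equation for $z$.
\end{theorem}

\begin{proof}
Fix $T>0$. Choose $\kappa>0$ small, and then $\varepsilon\in(0,\kappa^4)$ small. Keeping $c=\chi=0$, we steer $(a,\dot a,w,\dot w)$ to $(\kappa^2,0,\varepsilon,-\varepsilon/\kappa^2)$. Then we keep $a=\kappa^2$ and $w=\varepsilon\exp(-t/\kappa^2)$. Meanwhile we bring $c$ to rest at $\kappa$, move $\chi$ away from $0$ and back, and bring $c$ to rest at $0$. Finally, we steer $(a,\dot a,w,\dot w)$ to $0$.

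All of this can be done in time $T/2$. The first three terms in $\dot z$ vanish throughout, so we reach a point of the $z$-axis with $z<0$. A closed path with $\chi=0$ and $c\dot a\not\equiv0$ reaches one with $z>0$. Scaling the controls, we reach a neighborhood of $0$ in the $z$-axis. The first eight equations form a controllable linear system, and we conclude as in Proposition \ref{stlc} that \eqref{EX} is STLC.

Now let $T$ be small, and consider a trajectory from $0$ with $z(T)<0$. Let $\eta=\max|c\chi w|>0$ be attained at $t_0$, and let $\kappa=|c(t_0)|$. By Lemma \ref{peak} with $x(t)=t$, the functions $c\dot a$, $c(a\dot w+w)$ and $\chi(a-c^2)$ are bounded by $(CT\eta^{12})^{1/3}\le\eta^4$. Since all coordinates are small, each of $\kappa$, $|\chi(t_0)|$ and $|w(t_0)|$ is at least $2\eta$. In particular, $|a(t_0)-\kappa^2|\le\eta^3$.

On $[t_0-\kappa/2,t_0]\subset[0,T]$ we have $|c|\ge\kappa/2\ge\eta$. So $|\dot a|\le\eta^3$ and $|a\dot w+w|\le\eta^3$ there, and it follows that $0<a\le2\kappa^2$ on this interval. By variation of constants,
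\[
2\eta\le|w(t_0)|\le\exp\big(-1/(4\kappa)\big)+\eta^3.
\]
Hence $\eta\le\exp(-1/(4\kappa))$. With $\bar c=\max|c|\le T$, we obtain
\[
z(T)\ge-\eta^{12}\ge-\exp(-3/\bar c),\qquad\int_0^Tc^{2N}dt\ge\frac{\bar c^{\,2N+1}}{2N+1}.
\]
For small $T$ the sum of these two quantities is nonnegative. So the perturbed system cannot reach the half-space $\{z<0\}$ in small time.
\end{proof}

\end{document}
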